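\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Curvature estimates for Einstein five-manifolds]{Curvature estimates for collapsed Einstein five-manifolds with small mean $L^2$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We prove an $\ep$-regularity theorem for five dimensional Einstein manifolds which needs {\bf no lower volume bound}: if the scale invariant mean of $|\Rm|^2$ over a ball is small, then the curvature is bounded on the ball of half the radius. This statement is classical in dimensions at most four and false in dimensions at least six. As consequences we obtain a codimension four estimate for the region of high curvature, and a gap theorem for complete Ricci flat five-manifolds.

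\section{Introduction}

This paper is concerned with pointwise curvature bounds for Einstein manifolds whose volume may be arbitrarily small. We work in the following setting.

\medskip
\noindent({\bf A}): $(M^n,g)$ is a smooth Einstein manifold, $\Ric=\lambda g$, which need not be complete or orientable, and the ball $B_{2r}(p)$ has compact closure in $M$.
\medskip

The problem we consider is whether there is a constant $\ep(n)>0$ such that
\begin{equation}\label{small}
r^4\fint_{B_{2r}(p)}|\Rm|^2\,dV\le \ep(n)
\end{equation}
forces $|\Rm|\le C(n)r^{-2}$ on $B_r(p)$.

With the exponent $n/2$ in place of $2$, such an estimate follows from Moser iteration. See Anderson \cite{An1} and Bando--Kasue--Nakajima \cite{BKN}, and \cite{An3} for the version without a volume bound. The answer is therefore positive for $n\le4$. For $n=4$, Cheeger and Tian \cite{CT} proved the much stronger theorem in which the mean is replaced by the integral.

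For $n>4$ the exponent $2$ is too small for Moser iteration. The $L^2$ theory of Cheeger--Colding--Tian \cite{CCT} and Cheeger \cite{Ch}, and the estimates of Cheeger--Naber \cite{CN} and Jiang--Naber \cite{JN}, assume a lower volume bound. The regularity theorem of Naber--Zhang \cite{NZ} allows collapse, but requires the local fundamental group to have maximal rank. The introduction of \cite{LZ} gives a recent account of the regularity problem in the collapsed case.

For $n\ge6$ the answer is negative (Remark \ref{sharp}). We settle the remaining dimension, which to our knowledge was open.

\begin{thm}\label{main}
There are constants $\ep>0$ and $C<\infty$ with the following property. Let $(M^5,g)$, $p$, $r$ be as in ({\bf A}), and assume that $r^4\fint_{B_{2r}(p)}|\Rm|^2dV\le\ep$. Then
\begin{equation}\label{mainest}
\sup_{B_r(p)}|\Rm|^2\le C\fint_{B_{2r}(p)}|\Rm|^2\,dV .
\end{equation}
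\end{thm}

\begin{rem}\label{sharp}
The dimension, the exponent and the use of the mean cannot be improved.

i) Calabi's Ricci flat metric \cite{Ca} on the canonical bundle of $\mathbb{CP}^2$ has Euclidean volume growth and finite $L^2$ curvature. On its product with $\R^{n-6}$, the left side of \eqref{small} is $O(r^{-2})$ as $r\to\infty$. So the theorem fails for every $n\ge6$.

ii) On the product of the Eguchi--Hanson space with $\R$ we have $r^{2q}\fint_{B_{2r}}|\Rm|^q\to0$ for $1\le q<2$.

iii) On its product with a short circle, $\int|\Rm|^2$ is as small as we like. So the unnormalised hypothesis of \cite{CT} does not suffice when $n=5$.
\end{rem}

Let $r_{\Rm}(x)$ be the supremum of those $s$ for which $|\Rm|\le s^{-2}$ on $B_s(x)$. Theorem \ref{main} shows that the set where this radius is small has codimension four.

\begin{thm}\label{mink}
Let $(M^5,g)$, $p$ be as in ({\bf A}), with $r=1$ and $|\lambda|\le4$. Then for $0<s\le\frac1{10}$ and a universal constant $C$,
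$$\Vol\{x\in B_1(p)\ |\ r_{\Rm}(x)<s\}\le Cs^4\int_{B_2(p)}|\Rm|^2\,dV .$$
\end{thm}

For complete Ricci flat manifolds we get a gap theorem, with no assumption on curvature decay or topology.

\begin{thm}\label{gap}
Let $(M^5,g)$ be complete, Ricci flat and not flat. Then
$$\liminf_{r\to\infty}\ r^4\fint_{B_r(p)}|\Rm|^2\,dV\ge\ep .$$
In particular $\limsup_{r\to\infty}r^{-4}\Vol(B_r(p))\le\ep^{-1}\int_M|\Rm|^2dV$.
\end{thm}

The proof of Theorem \ref{main} is by contradiction. Among the balls centred at points of high curvature we select one of least energy (Section \ref{s2}). The resulting limits are quotients $\R^5/G$ (Section \ref{s3}). We then use the Chern--Gauss--Bonnet formula on four dimensional hypersurfaces, in two ways. Together with a slicing argument, it excludes regions whose volume grows like $r^5$ (Section \ref{s4}). Where the volume grows like $r^4$, it produces a harmonic one-form. The Bochner formula for this form prevents $r^{-4}\Vol(B_r)$ from increasing slowly over many scales (Section \ref{s5}).

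Several ingredients come from earlier work. Limits of frame bundles are due to Fukaya \cite{Fu}. Slicing by harmonic functions, to detect curvature in codimension four, goes back to \cite{CCT,Ch}. Lemma \ref{GB} adapts the familiar argument that excludes non-trivial ALE spaces in odd dimensions. The length of a collapsing circle near an isolated singular point is studied in dimension four, by other methods, in \cite{SZ,LZ}.

\section{Balls of least energy and their limits}\label{s2}

From now on $n=5$. We pass to subsequences without comment, and $o(1)$ refers to $i\to\infty$. With $\omega_k$ the volume of the unit ball of $\R^k$, put
$$E(x,r)=\int_{B_r(x)}|\Rm|^2dV,\qquad v(x,r)=\frac{\Vol(B_r(x))}{r^4},\qquad \sigma(x,r)=\frac{\Vol(B_r(x))}{\omega_5r^5}.$$
Besides Bishop--Gromov comparison we use three standard facts.

\smallskip
\noindent{\it Mean value inequality} \cite{LS,Li}. If $\Ric\ge-Kr^{-2}$, $f\ge0$ and $\Delta f\ge-Kr^{-2}f$ on a relatively compact ball $B_r(x)$, then $f(x)^2\le C(K)\fint_{B_r(x)}f^2$. This applies to the norm of a harmonic one-form. It applies to $|\Rm|$ if $g$ is Einstein and $r^2|\Rm|$ is bounded on the ball. Under such a curvature bound we also have interior derivative estimates, by pulling back with $\exp_x$.

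\smallskip
\noindent{\it Anderson's theorem} \cite{An2}. There is a $\delta>0$ such that, for Einstein metrics, $r^2|\lambda|\le\delta$ and $\sigma(x,r)\ge1-\delta$ imply $r_{\Rm}(x)\ge\delta r$.

\smallskip
\noindent{\it Volume convergence} \cite{CC2}. Under Gromov--Hausdorff convergence with a lower Ricci bound, the volumes of balls converge to the measures $\cH^5$ of the limit balls.
\smallskip

To prove Theorem \ref{main} we may take $r=1$. Note that $\lambda^2\le C\fint|\Rm|^2$. It suffices to bound $|\Rm|$ on $B_{3/2}(p)$ by a universal constant, since the mean value inequality then gives \eqref{mainest}. Assume that this is impossible. Then there are $(M_i,g_i,p_i)$ as in ({\bf A}) with
$$\ep_i:=\fint_{B_2(p_i)}|\Rm|^2dV\to0,\qquad \sup_{B_{3/2}(p_i)}|\Rm|\to\infty .$$

For $x\in B_{7/4}(p_i)$ let $\theta(x,r)=E(x,r)/v(x,r)$ if $r\le\frac1{16}$, and $\theta(x,r)=\ep_i$ if $r>\frac1{16}$. Volume comparison gives
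\begin{equation}\label{comp}
\theta(x,r)\le C(1+\delta/r)^5\,\theta(y,r+\delta)\qquad\text{if }d(x,y)\le\delta\le\tfrac1{32}.
\end{equation}
We shall minimise the weighted energy
$$\Theta(x,r)=\int_1^\infty\theta(x,tr)\,e^{1-t}\,dt .$$

Let $\varrho(y)=|\Rm|(y)^{-1/2}$. We call $y$ a {\it peak} if $\varrho(y)\le\frac1{32}$ and $|\Rm|\le4|\Rm|(y)$ on $B_{\varrho(y)}(y)$. By the mean value inequality,
\begin{equation}\label{peak}
\theta(y,\varrho(y))\ge c>0\qquad\text{at every peak.}
\end{equation}
If $\varrho(z)$ is small, there is a peak $y$ with $\varrho(y)\le\varrho(z)$ and $d(y,z)\le2\varrho(z)$. One finds it by moving repeatedly to a point that violates the definition.

We start with a peak $x\in B_{8/5}(p_i)$ for which $\varrho(x)\to0$, and a radius $r\ge\varrho(x)$ with $r\to0$ and $\ep_i/r\to0$. Then $\Theta(x,r)\le C\ep_i/r\to0$. Let $L_i$ be the value of $r^{-1/2}$ for this initial radius. If there are a peak $y\in B_{L_ir}(x)$ and an $s\in[\varrho(y),r/2]$ with $\Theta(y,s)<\Theta(x,r)$, we replace $(x,r)$ by $(y,s)$ and repeat.

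The centres move by at most $2/L_i$ in total. The process stops, because $\varrho$ has a positive lower bound on $B_2(p_i)$. Rescale so that the last radius is $1$, and transport $\theta$ and $\Theta$ by this scaling. We arrive at the following setting.

\medskip
\noindent({\bf B}): $\lambda_i\to0$, $L_i\to\infty$, $x_i\in M_i$ is a peak, $0<\eta_i:=\Theta(x_i,1)\to0$, and
\begin{equation}\label{min}
\Theta(y,s)\ge\eta_i\quad\text{for every peak }y\in B_{L_i}(x_i)\text{ and every }s\in[\varrho(y),\tfrac12].
\end{equation}

Now $\theta=E/v$ for bounded radii, and \eqref{comp} holds for bounded $\delta$, once $i$ is large. By \eqref{comp} and \eqref{peak} we have $\varrho(x_i)\to0$. The rest of the proof shows that ({\bf B}) cannot occur.

We call $(y_i,r_i)$ {\it controlled} if $d(x_i,y_i)$ is bounded, $r_i\le1$, and
$$\theta(y_i,tr_i)\le Ce^t\eta_i\qquad\text{for all }t\ge1,$$
with $C$ independent of $i$. By \eqref{comp}, $(x_i,1)$ is controlled. The same inequality gives the following criterion.

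\begin{rem}\label{crit}
Let $(y_i,r_i)$ be controlled, $d(y_i,y_i')\le Cr_i$ and $r_i'\le r_i$. Assume that $\theta(y_i',s)\le C\eta_i$ for $r_i'\le s\le\rho r_i$, where $\rho>0$ is fixed. Then $(y_i',r_i')$ is controlled.
\end{rem}

Given a controlled sequence, rescale so that $r_i=1$, and put
$$\nu_i=\frac{dV}{\Vol(B_1(y_i))},\qquad m_i=\eta_i^{-1}|\Rm|^2\nu_i .$$
By its {\it limit} we mean a pointed Gromov--Hausdorff limit $(X,y)$, together with weak limits $\nu$ and $m$ of these measures. We may assume that the $1$-Lipschitz functions $\min(r_{\Rm},1)$ converge. Let $\cS$ be the zero set of their limit, and let $\cR=X\setminus\cS$. On $X$ we define
$$v_\infty(z,t)=\frac{\nu(B_t(z))}{t^4},\qquad\theta_\infty(z,t)=\frac{m(B_t(z))}{v_\infty(z,t)},$$
and we define $\Theta_\infty$ from $\theta_\infty$ as above. If $z_i\to z$, then $\theta(z_i,t)/\eta_i\to\theta_\infty(z,t)$ for almost every $t$. We write $T_\rho$ for the $\rho$-neighbourhood of a set.

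\begin{lem}\label{basic}
In the limit of a controlled sequence the following hold.

i) The curvature and its derivatives tend to zero over compact subsets of $\cR$.

ii) $\Theta_\infty(z,\rho)\ge1$ for $z\in\cS$ and $\rho\le\frac12$.

iii) $\nu(T_\rho(\cS)\cap B_R(y))\le C_R\,\rho^4$ for $\rho\le\frac12$.
\end{lem}

\begin{proof}
Part i) follows from the mean value inequality, since $\eta_i\to0$.

A point $z\in\cS$ is a limit of peaks $z_i$ with $\varrho(z_i)\to0$. By \eqref{comp}, $\theta(z_i,t\rho)\le Ce^{t/2}\eta_i$ for $t\ge1$. So ii) follows from \eqref{min} by dominated convergence.

For iii), take a maximal $\rho$-separated set $\{z_j\}$ in $\cS\cap B_{R+1}(y)$. The balls $B_{t\rho}(z_j)$ overlap at most $Ct^5$ times for $t\ge1$. By ii),
\begin{align*}
\sum_j\nu(B_\rho(z_j))&\le\int_1^\infty(t\rho)^4\sum_jm(B_{t\rho}(z_j))\,e^{1-t}dt\\
&\le C\rho^4\int_1^\infty t^9\,m(B_{R+1+t/2}(y))\,e^{-t}dt\le C_R\,\rho^4 .
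\end{align*}
Since $\nu$ is doubling, iii) follows.
\end{proof}

\section{The flat structure of the limits}\label{s3}

In this section we develop the flat structure over $\cR$ onto all of $\R^5$. Following \cite{Fu}, we use frames to keep track of the collapsed directions.

\begin{thm}\label{flat}
The limit $X$ of a controlled sequence is isometric to $\R^5/G$, for a closed group $G$ of Euclidean motions. The projection $\pi:\R^5\to X$ has the following properties.

i) If $z_i\to z\in\cR$, then near the origin $\exp_{z_i}$ subconverges to $\pi\circ h$ for a Euclidean motion $h$. The pulled back metrics converge smoothly to the Euclidean metric.

ii) $G$ has a bi-invariant Haar measure such that, with $\bar\varphi(\pi\xi)=\int_G\varphi(g\xi)\,dg$,
\begin{equation}\label{haar}
\int_{\R^5}\varphi\,d\xi=\int_X\bar\varphi\,d\nu\qquad\text{for all Borel functions }\varphi\ge0 .
\end{equation}

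iii) $\tilde\cS:=\pi^{-1}(\cS)$ has locally finite $\cH^1$ measure.
\end{thm}

Smooth convergence of functions and tensors over $\cR$ will always refer to the charts in i).

\begin{proof}
{\it Step 1: developments.} Give the orthonormal frame bundle of $M_i$ its usual connection metric. These bundles subconverge to a space $F$ with an $O(5)$ action, and $F/O(5)=X$.

For $\xi\in\R^5$, let $\Phi_i^\xi(f)$ be the parallel transport of the frame $f$ along the geodesic with initial velocity $f\xi$, up to time one. These flows are uniformly Lipschitz near trajectories that stay over a compact subset of $\cR$. They converge to a flow $\Phi^\xi$ on $F$, which is defined as long as the trajectory stays over $\cR$.

A {\it development} is a map $e$ from an open subset of $\R^5$ to the part of $F$ over $\cR$, such that $e(\xi+\zeta)=\Phi^\zeta(e(\xi))$ for all $\xi$ and all small $\zeta$. Two developments on a connected set coincide if they agree at one point. If $g$ is a Euclidean motion with linear part $A$, then $e^g(\xi)=e(g\xi)A$ is again a development.

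For $f$ over $\cR$, the map $e_f(\xi)=\Phi^\xi(f)$ is defined on an open star-shaped set $U_f$. By the Jacobi equation and Lemma \ref{basic} i), the metrics pulled back by the exponential maps converge smoothly on $U_f$ to the Euclidean metric. The radially parallel frames converge to the constant frame. Hence $e_f$ is a development.

{\it Step 2: there is an $f$ with $\cH^4(\R^5\setminus U_f)=0$.} Realise the convergence in a common metric space. Let $T^i_\rho$ be the set of points of $M_i$ at distance less than $\rho$ from $\cS$. For $q\in B_1(y_i)$, let $h_{i,R,\rho}(q)$ be the measure of the set of unit vectors at $q$ whose geodesics meet $T^i_\rho$ within time $R$.

Such a geodesic spends time at least $\rho$ in $T^i_{2\rho}$ before time $R+1$. The geodesic flow preserves Liouville measure, so Lemma \ref{basic} iii) gives
$$\limsup_i\int h_{i,R,\rho}\,d\nu_i\le C_R\,\rho^3 .$$
Multiply by $2^{-R}C_R^{-1}\rho^{-2}$ and sum over integers $R$ and dyadic $\rho$, in a range that grows slowly with $i$. We find points $q_i\to q\in\cR$ such that $\limsup_ih_{i,R,\rho}(q_i)\le C_R'\rho^2$ for all these $R$ and $\rho$. Let $f$ be a limit of frames at $q_i$.

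Let $D_R$ be the set of unit vectors $\xi$ with $R\xi\notin U_f$, and fix $\xi\in D_R$. For large $i$, the geodesic in direction $\xi$ meets $T^i_{\rho/10}$ within time $R$. Then every geodesic whose direction is within $\rho/(4R)$ of $\xi$ meets $T^i_\rho$ within time $R$. Otherwise the curvature would be $o(1)$ on the $\rho/2$-neighbourhood of that geodesic, and the Jacobi equation would keep the geodesic in direction $\xi$ within distance $\rho/3$ of it.

It follows that a $\rho/R$-separated subset of $D_R\subset S^4$ has at most $C_R''\rho^{-2}$ points. So $D_R$ has dimension at most two, and $\R^5\setminus U_f$ has dimension at most three. Recall that a closed $\cH^4$-null set disconnects no ball and is missed by almost every segment.

{\it Step 3: the group.} The projection of $e_f$ to $X$ is locally $1$-Lipschitz on $U_f$. By Step 2 it extends to a $1$-Lipschitz map $\pi:\R^5\to X$.

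For $\xi\in U_f$, the map $\xi+\zeta\mapsto\Phi^\zeta(e_f(\xi))$ is a development on the ball of radius $d(\pi\xi,\cS)$ about $\xi$. It agrees with $e_f$ on the connected dense part of this ball that lies in $U_f$. Thus $e_f$ extends to a development $e$ on $U=\pi^{-1}(\cR)$. For $\xi\in U$ and $s<d(\pi\xi,\cS)$, the map $\pi$ is a limit of exponential maps on $B_s(\xi)$. Therefore
\begin{equation}\label{onto}
\pi(B_s(\xi))=B_s(\pi\xi).
\end{equation}

Let $G$ be the set of motions $g$ with $e^g=e$ on the connected dense set $U\cap g^{-1}U$. Its elements preserve $\pi$, and it is a closed group. If $\pi\xi=\pi\xi'\in\cR$, then $e(\xi)=e(\xi')A$ for some $A\in O(5)$. The motion with linear part $A$ that sends $\xi$ to $\xi'$ belongs to $G$, by uniqueness of developments. So the fibres of $\pi$ in $U$ are orbits.

Take small balls about two points of $\cR$. By the segment inequality \cite{CC1}, minimising geodesics of $M_i$ between these balls spend on average time at most $C\rho^4$ in $T^i_{2\rho}$. For small $\rho$, one of them therefore misses $T^i_\rho$. Hence any two points of $\cR$ are joined in $\cR$ by an almost minimising path. Lifting such paths by \eqref{onto}, we see that $U/G\to\cR$ is a surjective isometry. Completing both sides gives $X=\R^5/G$. Part i) follows, since every point of $F$ over $\cR$ has the form $e(\xi)A$.

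{\it Step 4: the measure.} Use a right Haar measure to define $\bar\varphi$, and let $\tilde\nu$ be the measure $\varphi\mapsto\int\bar\varphi\,d\nu$ on $\R^5$. If $\varphi\in C_c^\infty(U)$, Lemma \ref{smooth} gives compactly supported functions on $M_i$ which converge smoothly to $\bar\varphi$. Their Laplacians have integral zero, so $\int\Delta\varphi\,d\tilde\nu=0$.

By Lemma \ref{basic} iii), $\tilde\nu(T_\rho(\tilde\cS))=O(\rho^4)$ locally. Cutting off near $\tilde\cS$ at scale $\rho$ therefore causes an error $O(\rho^2)$. So $\tilde\nu$ is a non-negative harmonic function on $\R^5$, and hence a constant. Scaling the Haar measure gives \eqref{haar}. The Haar measure is also left invariant, because $G$ preserves the left side of \eqref{haar}. Finally, the bound $O(\rho^4)$ implies iii).
\end{proof}

\section{The Gauss--Bonnet formula and cone points}\label{s4}

Let $X=\R^5/G$ be the limit of a controlled sequence, and let $G^0$ be the identity component of $G$. If $G^0$ fixes $\xi$, then the orbit $G\xi$ is discrete. Let $2r_\xi\in(0,\infty]$ be the least distance between its points. Near $\pi\xi$ the space $X$ is the cone $\R^5/G_\xi$, where $G_\xi$ is the stabiliser. By \eqref{haar},
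\begin{equation}\label{cone}
\nu(B_r(\pi\xi))=\omega_5r^5/{\rm Haar}(G_\xi)\qquad\text{for }r<r_\xi .
\end{equation}
We show that such cone points do not occur when $\cS\neq\emptyset$. The first step depends on the dimension being odd.

\begin{lem}\label{GB}
Let $G^0$ fix $\xi$, and let $z_i\to\pi\xi$. Assume that some sphere about $\xi$, of radius less than $r_\xi$, misses $\tilde\cS$. Then $\sigma(z_i,r)\to1$ for all $r<r_\xi$, and $\xi\notin\tilde\cS$.
\end{lem}

\begin{proof}
Let $s$ be the radius of the sphere. The function $d(\cdot,G\xi)$ is smooth near the level $s$. By Lemma \ref{smooth}, it is there a smooth limit of functions $f_i$ on $M_i$. For $t$ near $s$, the level set $\Sigma=\{f_i=t\}$ bounds a compact domain $W$, and its sectional curvatures are $t^{-2}+o(1)$. The Chern--Gauss--Bonnet formula gives
$$2\chi(W)=\chi(\Sigma)=(2+o(1))\frac{\Vol(\Sigma)}{5\omega_5t^4}.$$
Thus $\chi(W)$ is a positive integer, and $\Vol(\Sigma)\ge(1-o(1))\,5\omega_5t^4$.

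By the coarea formula, an annulus about $z_i$ has asymptotically Euclidean volume. Bishop--Gromov comparison and \eqref{cone} give $\sigma(z_i,r)\to1$. Anderson's theorem gives $\xi\notin\tilde\cS$.
\end{proof}

\begin{thm}\label{nofix}
If the limit of a controlled sequence has $\cS\ne\emptyset$, then $G^0$ has no fixed point.
\end{thm}

\begin{proof}
Assume that $G^0$ has a fixed point. We work in the rescaled metrics which converge to $X$.

{\it Step 1: a segment of cone points.} There is a fixed point $\xi$ such that every sphere about $\xi$ of radius less than $r_\xi$ meets $\tilde\cS$. Indeed, suppose that the given fixed point does not have this property. Then the sequence is non-collapsed by Lemma \ref{GB}, so $G^0$ is trivial. By the same lemma, any $\xi\in\tilde\cS$ has the property.

By Theorem \ref{flat} iii), one of these spheres meets $\tilde\cS$ in a finite set. A point $\zeta$ of this set is fixed by $G^0$, and $G_\zeta\subset G_\xi$. So $G_\zeta$ fixes the line through $\xi$ and $\zeta$ pointwise. Near $z=\pi\zeta$, the space $X$ is therefore a product $\R\times(\R^4/G_\zeta)$. We call the first factor the axis.

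Take $z_i\to z$ and a small $\rho>0$, and put $\sigma_i=\sigma(z_i,\rho)$. Either $\sigma_i\to0$ (the collapsed case), or $\sigma_i\to1/\#G_\zeta$. In the second case the limit is at most $\frac12$, by Anderson's theorem, since $z\in\cS$.

{\it Step 2: a slice of small energy.} The point $z$ is interior to a minimising segment of the axis. Let $u_i$ be the harmonic replacement on $B_{4\rho}(z_i)$ of the distance from an endpoint, with a constant subtracted. If $\rho$ is small, the estimates of \cite[Section 6]{CC1} show that $u_i$ is within $\rho/10$ of the axial coordinate. The Cheng--Yau estimate gives $|\nabla u_i|\le C$ on $B_{2\rho}(z_i)$. The limit of $u_i$ takes every value in $[-\rho/4,\rho/4]$ on the part of the axis in $B_{\rho/2}(z)$.

Let $\mu_i$ be the image under $u_i$ of the measure $|\Rm|^2dV$ on $B_{2\rho}(z_i)$. Its mass is at most $C\eta_i\sigma_i$. By the Hardy--Littlewood maximal inequality, there is an $s_i\in[-\rho/4,\rho/4]$ such that
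\begin{equation}\label{HL}
\mu_i([s_i-h,s_i+h])\le C\eta_i\sigma_ih\qquad\text{for all }h>0 .
\end{equation}
Hence there are constants $A,c>0$ such that
\begin{equation}\label{slice}
\theta(q,r)\le A\eta_i\frac{\sigma_i}{\sigma(q,r)},\qquad\sigma(q,r)\ge c\,\sigma_i,
\end{equation}
whenever $q\in B_\rho(z_i)$ and $|u_i(q)-s_i|\le r\le\rho$.

{\it Step 3: descending along the slice.} Put $\sigma_i^*=(A+2)\sigma_i$ in the collapsed case, and $\sigma_i^*=\frac34$ otherwise. Call $(q,r)$ {\it admissible} if $0<r\le\rho$ and
$$d(q,z_i)\le\rho-\sqrt{\rho r},\qquad|u_i(q)-s_i|\le r,\qquad\sigma(q,r)\le\sigma_i^* .$$
For each fixed small $r$ and all large $i$, admissible pairs exist near the axis, by \eqref{cone}. On the other hand, $M_i$ is smooth and $\sigma_i^*\le\frac34$. So there is an admissible pair $(q_i,t_i)$ with least radius $t_i>0$, and $t_i\to0$.

By \eqref{slice} and Remark \ref{crit}, $(q_i,Lt_i)$ is controlled for each fixed $L\ge1$. Let $X'=\R^5/G'$ be the limit of $(q_i,t_i)$, and denote its data by primes. Then Lemma \ref{basic} ii) holds in $X'$ for all radii.

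For $L\ge1$ we have $c\,\sigma_i\le\sigma(q_i,Lt_i)\le(1+o(1))\sigma_i^*$. Hence $\nu'(B_L)\ge c'L^5$. Applying \eqref{haar} to the indicator functions of large balls, we see that $G'$ has finite Haar measure. So $G'$ is compact, and it has a fixed point $o$.

Take $o_i$ converging to the image of $o$, and put $\sigma_i'=\sigma(o_i,t_i)$. By \eqref{cone}, $\sigma(o_i,Lt_i)/\sigma_i'\to1$ for every $L>0$. Comparing large balls about $o_i$ and $q_i$ gives $\sigma_i'\le(1+o(1))\sigma_i^*$.

In particular $\sigma_i'$ does not tend to $1$. By Lemma \ref{GB}, $o\in\tilde\cS'$. Thus $\Theta_\infty'(o,L)\ge1$ for all $L$. For large $L$, this and \eqref{slice} give $\sigma_i'\le(A+o(1))\sigma_i$. In the non-collapsed case $\sigma_i'\to1/\#G'$, and this limit is at most $\frac34$, hence at most $\frac12$. In both cases
\begin{equation}\label{better}
\limsup_i\ \sigma_i'/\sigma_i^*<1 .
\end{equation}

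The functions $(u_i-s_i)/t_i$ converge to a Lipschitz function on $X'$. Its lift $u'$ is harmonic off $\tilde\cS'$, which is removable by Theorem \ref{flat} iii). So $u'$ is affine. If it were constant, \eqref{HL} would give $m'(X')<\infty$, and then $\Theta'_\infty(o,L)\to0$ as $L\to\infty$. Hence $\nabla u'\ne0$.

The group $G'$ preserves $u'$, so it fixes the line through $o$ in the direction $\nabla u'$. We may therefore choose the fixed point $o$ with $u'(o)=0$. Since $d(o_i,q_i)=O(t_i)$, \eqref{better} shows that $(o_i,t_i/2)$ is admissible for large $i$. This contradicts the choice of $t_i$.
\end{proof}

We can now compute the volumes of balls about points of $\cS$.

\begin{lem}\label{tube}
In the limit of a controlled sequence, let $z\in\cS$, and write $v(s)=v_\infty(z,s)$. Then $v(0):=\lim_{s\to0}v(s)$ exists, and
$$0<v(s)\le v(0)\le m(\{z\})\qquad\text{for all }s>0 .$$
If $\limsup_{s\to\infty}v(s)>0$, then $v(\infty):=\lim_{s\to\infty}v(s)$ exists and $v(s)\ge v(\infty)$ for all $s$. If moreover $v(\infty)=v(0)$, then $\pi^{-1}(z)$ is a straight line.
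\end{lem}

\begin{proof}
Let $O=\pi^{-1}(z)=G\xi$. Its components are orbits of $G^0$. They are unbounded, since the circumcentre of a bounded orbit would be a fixed point. They are one dimensional, by Theorem \ref{flat} iii).

So $G^0$ contains a one-parameter group which is transitive on one component. In suitable coordinates on $\R^4\times\R$, it acts by $(x',x^5)\mapsto(e^{tA}x',x^5+\gamma t)$, with $A$ skew and $\gamma>0$. Its generator has no zeros, so it is transitive on every component. The components are congruent, so we may assume that each is traversed with unit speed. Then $\gamma\le1$, with equality exactly when the components are lines.

There is an $\ell>0$ with $\ell\int_G\varphi(g\xi)\,dg=\int_O\varphi\,d\cH^1$ for all $\varphi$. The nearest point map $\Pi$ onto $O$ is defined almost everywhere and is equivariant. By \eqref{haar}, for Borel sets $J\subset O$,
\begin{equation}\label{push}
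\Vol\big(T_s(O)\cap\Pi^{-1}(J)\big)=\ell^{-1}s^4v(s)\,\cH^1(J).
\end{equation}
For small $s$ the tube formula gives $v(s)=\omega_4\ell$.

If $J$ is an arc, then $\Vol(T_s(J))\le\omega_4s^4\cH^1(J)+\omega_5s^5$. This is Hotelling's bound \cite{Ho}; it holds because moving a ball by $h$ adds volume at most $\omega_4s^4h$. Long arcs in \eqref{push} give $v(s)\le\omega_4\ell$. Letting $\rho\to0$ in Lemma \ref{basic} ii) gives $m(\{z\})\ge v(0)$.

Each component that meets $B_{s/2}(\xi)$ has length at least $s$ in $B_s(\xi)$. Taking $J=O\cap B_s(\xi)$, we see that there are at most $C\ell/v(s)$ such components. So if $\limsup_{s\to\infty} v(s)>0$, then $O$ has a finite number $k$ of components, and it lies in a cylinder $\{|x'|\le a\}$.

Each slice $\{x^5={\rm const}\}$ of $T_s(O)$ then contains a four-ball of radius $s$, and lies in one of radius $s+a$. The length of $O$ per unit of $x^5$ is $k/\gamma$. Applying \eqref{push} to long slabs yields
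$$\frac{\gamma}{k}\,\omega_4\ell\le v(s)\le\frac{\gamma}{k}\,\omega_4\ell\,(1+a/s)^4 .$$
This proves the remaining claims.
\end{proof}

\section{Volume estimates on collapsing necks}\label{s5}

We return to setting ({\bf B}), and write $d=d(x_i,\cdot)$ and $v_i(r)=v(x_i,r)$. We call a limit $(X,x)$ {\it straight} if $\cS=\{x\}$ and $\pi^{-1}(x)$ is a line. In that case the distance from $x$ lifts to $|x'|$ on $\R^4\times\R$, and $v_\infty(x,\cdot)\equiv1$.

\begin{lem}\label{top}
The limit of $(x_i,1)$ is straight. Moreover $v_i(1)\to0$ and $E(x_i,1)=(1+o(1))\eta_iv_i(1)$.
\end{lem}

\begin{proof}
We have $x\in\cS$, since $\varrho(x_i)\to0$. By Lemma \ref{tube}, $\theta_\infty(x,t)\ge1$ for all $t$. By Fatou's lemma, $\Theta_\infty(x,1)\le1$. Hence, for almost every $t\ge1$,
$$m(B_t(x))=m(\{x\})=v_\infty(x,0)=v_\infty(x,t).$$
So $\pi^{-1}(x)$ is a line, and $m$ is the unit mass at $x$. Every point of $\cS$ has positive mass, so $\cS=\{x\}$. Finally $\cH^5(X)=0$, which gives $v_i(1)\to0$.
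\end{proof}

By \eqref{peak}, $v_i(\varrho(x_i))\le CE(x_i,1)=o(v_i(1))$. For $0<\kappa\le\frac12$ we may therefore define
$$a_i(\kappa)=\max\{r\le1\ |\ v_i(r)=(1-\kappa)v_i(1)\}\ \ge\varrho(x_i).$$
For fixed $\kappa$, Lemma \ref{top} gives $a_i(\kappa)\to0$. We shall show that this loss of volume is impossible.

\begin{lem}\label{neck}
There is a $\kappa>0$ such that, with $a_i=a_i(\kappa)$, the following hold for large $i$.

i) $d^2|\Rm|\le1$ on $\{a_i/8\le d\le8\}$.

ii) There is a smooth function $b$ on $\{a_i/4\le d\le4\}$ such that
\begin{equation}\label{b}
|b/d-1|+\big||\nabla b|-1\big|+|b\nabla^2b-P|\le10^{-3},
\end{equation}
where at each point $P$ is an orthogonal projection of rank three with $P\nabla b=0$. If $t_i\in[a_i,1]$ and $(x_i,t_i)$ has a straight limit, then $b/t_i$ subconverges smoothly to a function of $|x'|$.

iii) There are $s_i\to0$ with $s_i/a_i\to\infty$, such that $(x_i,s_i)$ has a straight limit and $v_i(s_i)=(1-\kappa+o(1))v_i(1)$.
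\end{lem}

\begin{proof}
Let $\kappa_i\in(0,\frac12]$ converge to $\kappa_\infty$, and let $t_i\in[a_i(\kappa_i),1]$. By Lemma \ref{top}, $\theta(x_i,s)\le3\eta_i$ for $t_i\le s\le1$. So $(x_i,t_i)$ is controlled. By \eqref{comp} and \eqref{peak}, $\varrho(x_i)/t_i\to0$, so the base point $x$ of the limit lies in $\cS$.

If $t_i$ stays away from zero, the limit is straight by Lemma \ref{top}. If $t_i\to0$, then Lemma \ref{top} and the definition of $a_i$ give
\begin{equation}\label{mass}
(1-\kappa_\infty)\,m(X)\le v_\infty(x,t)\qquad\text{for }t\ge1 .
\end{equation}
When $\kappa_\infty=0$, this and Lemma \ref{tube} show that the limit is again straight.

Let $\psi\ge0$ be smooth, supported in $(\frac12,2)$, and positive on $[\frac23,\frac32]$. For $r\in2^{\Z}$, let $b_r$ be the mollification of $d$ at radius $\tau r$, as defined in Appendix A. Put
$$b=\frac{\sum_r\psi(b_r/r)\,b_r}{\sum_r\psi(b_r/r)} .$$
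In a straight limit, $b/t_i$ subconverges smoothly to a function of $|x'|$. As $\tau\to0$ this function tends to $|x'|$ in the scale invariant $C^2$ norm. Fix $\tau$ so that it satisfies \eqref{b} with $10^{-4}$ on the right.

Suppose that, for every $\kappa>0$, i) or ii) fails for infinitely many $i$. We can then choose $\kappa_i\to0$ and points of failure at distance comparable to some $t_i\in[a_i(\kappa_i),1]$. This contradicts straightness of the limit. So we may fix $\kappa$ for which i) and ii) hold.

In the limit of $(x_i,a_i)$ we have $v_\infty(x,t)\ge v_\infty(x,1)=1$ for $t\ge1$. Lemma \ref{tube} gives $v_\infty(x,\infty)\le1$. Hence $v_\infty(x,\infty)=1$. If $s_i/a_i\to\infty$ slowly enough, then $s_i\to0$ and $v_i(ts_i)/v_i(a_i)\to1$ for every $t>0$. In the limit of $(x_i,s_i)$, the set $\pi^{-1}(x)$ is therefore a line, by Lemma \ref{tube}. By i), $\cS=\{x\}$. This proves iii).
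\end{proof}

Let $N=\{a_i\le b\le1\}$ and $\Sigma_t=\{b=t\}$. The flow of $\nabla b/|\nabla b|^2$ identifies $N$ with $\Sigma_1\times[a_i,1]$. If $N$ is not orientable, we replace it by its orientation cover. Let $j\in\{1,2\}$ be the degree of the cover.

\begin{lem}\label{forms}
For large $i$, $N$ is connected and $H^1(N;\Z)\cong\Z$. Fix a generator, and let $\beta_t$ be the harmonic one-form on $\Sigma_t$ which represents it. There are numbers $K_i>0$ such that, whenever $t_i\in[a_i,1]$ and $(x_i,t_i)$ has a straight limit,
\begin{equation}\label{beta}
|\beta_{t_i}|=(1+o(1))\frac{K_i}{v_i(t_i)}\qquad\text{uniformly on }\Sigma_{t_i}.
\end{equation}
Moreover, the direction of $\beta_{t_i}$ converges locally to $\pm dx^5$.
\end{lem}

\begin{proof}
Write $\Sigma=\Sigma_{t_i}$, and let $\rho_i$ be the value of $d$ at one of its points. Scaled by $\rho_i^{-1}$, the hypersurface $\Sigma$ converges smoothly, in local charts, to the unit cylinder $S^3\times\R$. In the limit, the area elements of nearby level sets are proportional to $|x'|^3$, and $v_\infty$ is constant. So the coarea formula gives
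\begin{equation}\label{area}
\Vol(\Sigma)=(4j+o(1))\rho_i^3\,v_i(t_i).
\end{equation}

The limiting level set in $X$ is compact and connected. Nearby points of $\Sigma$ can be joined within $\Sigma$, by projecting a short geodesic along $\nabla b$. Hence $\Sigma$ is connected, and its intrinsic diameter is at most $C\rho_i$.

First take $t_i=1$. The curvature of $\Sigma_1$ is bounded and its volume tends to zero. By the Chern--Gauss--Bonnet formula, $\chi(\Sigma_1)=0$. The Weyl tensor of $\Sigma_1$ tends to zero, and its scalar curvature has a positive lower bound. So the Weitzenb\"ock formula for two-forms gives $b_2(\Sigma_1)=0$. Poincar\'e duality now gives $b_1(\Sigma_1)=1$. Let $\Gamma_i$ be the kernel of the resulting surjection $\pi_1(N)\to\Z$.

For general $t_i$, scale so that $\rho_i=1$. Let $\beta$ be the positive multiple of $\beta_{t_i}$ with $\fint_\Sigma|\beta|^2=1$. Since $\Ric_\Sigma\ge-o(1)$, the Bochner formula gives $\fint|\nabla\beta|^2\to0$. The mean value inequality and elliptic estimates bound $\beta$ and all its derivatives. Each ball of fixed radius carries a definite fraction of the volume of $\Sigma$. Therefore $\nabla\beta\to0$ smoothly, and $|\beta|\to1$ uniformly. Also $\Ric_\Sigma(\beta)=-\nabla^*\nabla\beta\to0$, so $\beta\to\pm dx^5$.

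Integrating $\beta_{t_i}$ now gives a fibration $\Sigma\to\R/\Z$. Its fibres are connected, have fundamental group $\Gamma_i$, and have sectional curvature $1+o(1)$. By Klingenberg's injectivity radius estimate and volume comparison, their universal covers have volume $2\pi^2+o(1)$. Undoing the scaling and using the coarea formula, we get
$$\int_\Sigma|\beta_{t_i}|=(1+o(1))\frac{2\pi^2\rho_i^3}{\#\Gamma_i}.$$
With \eqref{area}, this gives \eqref{beta} for $K_i=\pi^2/(2j\,\#\Gamma_i)$.
\end{proof}

The number $K_i$ does not depend on the level. This lets us compare the two ends of the neck.

\begin{thm}\label{conserve}
With $s_i$ as in Lemma \ref{neck}, we have $v_i(1)\le(1+o(1))\,v_i(s_i)$.
\end{thm}

\begin{proof}
Let $\alpha$ be the closed one-form on $N$ of least $L^2$ norm in the chosen cohomology class. It is harmonic in the interior, so $\Delta|\alpha|\ge-|\lambda_i||\alpha|$ weakly. Put
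$$Q_i=\frac{K_i}{v_i(1)},\qquad f(t)=\max_{\Sigma_t}|\alpha|,\qquad D(t)=\int_{\{a_i\le b\le t\}}|\alpha|^2dV .$$

By \eqref{b}, the metrics $h_t$ and the area elements $dA_t$ of the level sets satisfy
$$\partial_th_t\le\frac{2.01}{t}\,h_t,\qquad\partial_t\log dA_t\ge\frac{2.98}{t}.$$
For a one-form $\omega$ on $\Sigma_s$, let $\bar\omega$ be its pull-back under the projection $N\to\Sigma_s$. Then $\int_{\Sigma_t}|\bar\omega|^2\le(t/s)^{0.97}\int_{\Sigma_s}|\omega|^2$ for $t\le s$. Hence
\begin{equation}\label{ext}
\int_{\{a_i\le b\le s\}}|\bar\omega|^2dV\le\frac35\,s\int_{\Sigma_s}|\omega|^2dA .
\end{equation}

{\it The outer end.} Fix $\delta>0$. In the limit of $(x_i,1)$, the flow lines of $\nabla b$ are the rays orthogonal to the axis. So Lemma \ref{forms} gives $|\bar\beta_1|=(1+o(1))Q_i$ on $\{b\ge\delta\}$. By \eqref{ext} and \eqref{area},
$$\|\bar\beta_1\|_{L^2}^2\le(1+o(1))Q_i^2\,\Vol(N\cap\{b\ge\delta\})+C\delta^4Q_i^2v_i(1).$$

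On each level set, $\int_{\Sigma_t}|\alpha|^2\ge\int_{\Sigma_t}|\beta_t|^2$. Uniformly for $t\in[\delta,1]$, we have $|\beta_t|=(1+o(1))Q_i$, and $|\nabla b|$ is asymptotically constant on $\Sigma_t$. Thus
$$\|\alpha\|_{L^2}^2\ge(1-o(1))Q_i^2\,\Vol(N\cap\{b\ge\delta\}).$$

By minimality, $\|\bar\beta_1-\alpha\|_{L^2}^2=\|\bar\beta_1\|_{L^2}^2-\|\alpha\|_{L^2}^2$. Letting $\delta\to0$, we see that this is $o(Q_i^2v_i(1))$. Near $\Sigma_{1/2}$, interior estimates bound $\alpha/Q_i$ and its gradient. Therefore
\begin{equation}\label{outer}
f(\tfrac12)=(1+o(1))Q_i .
\end{equation}

{\it The inner end.} Replace $\alpha$ on $\{b\le s\}$ by the pull-back of $\alpha|_{\Sigma_s}$. This changes $\alpha$ by the differential of a Lipschitz function. Minimality and \eqref{ext} give $D(s)\le\frac23sD'(s)$. With \eqref{area}, we obtain
$$D(4a_i)\le(4a_i/s_i)^{3/2}D(s_i)\le C(a_i/s_i)^{3/2}s_i^4\,v_i(s_i)f(s_i)^2 .$$
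A ball of radius $a_i/2$ centred on $\Sigma_{2a_i}$ has volume at least $c\,a_i^4v_i(a_i)$. Also $v_i(a_i)/v_i(s_i)\to1$. The mean value inequality gives
\begin{equation}\label{inner}
f(2a_i)\le C(s_i/a_i)^{5/4}f(s_i).
\end{equation}

{\it Comparison.} By \eqref{b}, $\Delta b^2\ge7$ and $\Delta b^{-3/2}\le-\frac12b^{-7/2}$. For large $i$, the positive function
$$\Psi=f(\tfrac12)\big(1+|\lambda_i|(1-b^2)\big)+f(2a_i)\,(2a_i/b)^{3/2}$$
therefore satisfies $\Delta\Psi+|\lambda_i|\Psi\le0$. It dominates $|\alpha|$ on the boundary of $\{2a_i\le b\le\frac12\}$. By the maximum principle, it does so in the interior too. Evaluating on $\Sigma_{s_i}$, and using \eqref{outer} and \eqref{inner}, we find
$$f(s_i)\le(1+o(1))Q_i+C(a_i/s_i)^{1/4}f(s_i).$$
Since $a_i/s_i\to0$, this gives $f(s_i)\le(1+o(1))K_i/v_i(1)$.

On the other hand, $\beta_{s_i}$ has least $L^2$ norm in its class on $\Sigma_{s_i}$. So \eqref{beta} gives $f(s_i)\ge(1-o(1))K_i/v_i(s_i)$. The two bounds prove the theorem.
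\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{conserve} contradicts Lemma \ref{neck} iii). So setting ({\bf B}) does not occur, and the reduction in Section \ref{s2} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mink}]
If $x\in B_1(p)$ and $r_{\Rm}(x)<s$, then Theorem \ref{main} gives $\Vol(B_{2s}(x))\le Cs^4E(x,2s)$. Take a maximal disjoint family of such balls. The concentric balls of radius $4s$ cover the set in question. Volume doubling and summation give the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Suppose that $r^4\fint_{B_r(p)}|\Rm|^2\le\ep$ along a sequence $r\to\infty$. Theorem \ref{main} gives $|\Rm|^2\le Cr^{-4}$ on $B_{r/2}(p)$ along this sequence, so $g$ is flat. The volume bound follows from the first assertion.
\end{proof}

\section{Appendix A}

We record the smoothing procedure used above. Fix a radial function $\phi\in C_c^\infty(B_1(0))$ on $\R^5$, with $\phi\ge0$ and integral one. The {\it mollification at radius $\tau$} of a locally bounded Borel function $f$ on $M_i$ is
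$$f^\tau(z)=\tau^{-5}\int_{T_zM_i}f(\exp_z\xi)\,\phi(\xi/\tau)\,d\xi .$$
The next lemma uses only part i) of Theorem \ref{flat}.

\begin{lem}\label{smooth}
Let $K\subset\cR$ be compact.

i) Let $f_i$ converge uniformly near $K$ to a continuous function $f$ on $X$, and let $\tau$ be small. Then $f_i^\tau$ converges smoothly over $K$, and the lift of the limit is the Euclidean mollification of $f\circ\pi$.

ii) If $f\circ\pi$ is smooth near $\pi^{-1}(K)$, then $f$ is a smooth limit over $K$ of functions on $M_i$. If $f$ has compact support in $\cR$, these may be chosen with compact support.
\end{lem}

\begin{proof}
Pull back $f_i$ and $g_i$ by one of the charts of Theorem \ref{flat} i). The chart is a local isometry, so mollification commutes with this pull-back. For small $\tau$, mollification in the chart is integration against a smooth kernel which is determined by the metric. The metrics converge smoothly to the Euclidean metric. Hence the kernels converge smoothly to $\tau^{-5}\phi((\xi-\zeta)/\tau)$. This proves i).

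For ii), compose $f$ with Borel Gromov--Hausdorff approximations $M_i\to X$. Then apply i), letting $\tau$ tend to zero sufficiently slowly as $i\to\infty$.
\end{proof}

\end{document}
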